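\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\one}{\mathbf 1}
\newcommand{\uu}{\mathbf u}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{$O(1)$-Approximation for $k$-Median with Non-Uniform Hard Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study metric $k$-median with hard capacities (CkM). The input consists of clients and facilities in a metric space, and every facility has its own capacity. The task is to open at most $k$ facilities and assign the clients to them, within the capacities, at minimum total distance.

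We give a randomized polynomial-time $O(1)$-approximation for CkM. It opens at most $k$ facilities, each at most once, and exceeds no capacity. The best previous ratio was $O(\log k)$. Earlier polynomial-time constant ratios required augmenting either $k$ or the capacities by a factor of $1+\eps$.
\end{abstract}

\section{Introduction}

An instance of capacitated $k$-median (CkM) has a set $F$ of facilities with integer capacities $u_i$, a set $J$ of clients, a metric $d$ on $F\cup J$, and an integer $k$. We seek $S\subseteq F$ and an assignment $\sigma\colon J\to S$ such that
\begin{enumerate}
\item $|S|\le k$,
\item $|\sigma^{-1}(i)|\le u_i$ for all $i\in S$,
\end{enumerate}
with $\sum_j d(j,\sigma(j))$ as small as possible.

A basic question about any problem with hard capacities is whether a constant ratio requires augmented resources. We show that for CkM it does not.

\paragraph*{Background and Prior Work.}
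For vertex cover with hard capacities, the answer depends on the weights. The weighted problem is as hard as set cover~\cite{CN}, which motivates bi-approximations such as that of Kao, Tu and Lee~\cite{KTL}. The unweighted problem has an $f$-approximation on hypergraphs of rank $f$, with no augmentation~\cite{Kao,Wong}. Capacitated facility location also has constant ratios with no augmentation~\cite{PTW,BGG,ASS}.

For CkM the question has remained open, even for uniform capacities; see Dai and Li~\cite{DaiLi} for a recent account. Tree embeddings give the ratio $O(\log k)$~\cite{ABMMW}. Constant ratios were first obtained with capacities augmented by a constant factor~\cite{CGTS,CR}. Li~\cite{Li15,Li16} showed that $(1+\eps)k$ facilities suffice for uniform or soft capacities. Byrka et al.~\cite{BRU} and Demirci and Li~\cite{DL} showed that capacities $(1+\eps)u_i$ suffice. The work closest to ours is~\cite{DaiLi}, which treats non-uniform hard capacities under either augmentation, with ratios $O(\eps^{-5})$ and $O(\eps^{-6})$.

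\paragraph*{Further Related Work.}
Constant ratios with no augmentation are known in time exponential in $k$~\cite{ABMMW,CL}. Cheng, Mo and Ding~\cite{CMD} open $(1+\eps)k$ facilities in doubling metrics and obtain ratios that stay bounded as $\eps\to0$.

\paragraph*{Our Result and Approach.}

\begin{theorem}\label{main}
CkM with arbitrary hard capacities has a randomized polynomial-time $O(1)$-approximation in general metrics.
\end{theorem}

The constant is very large and we do not optimize it. Soft capacities are covered by making $k$ copies of each facility.

We maintain a solution of cost $O(\OPT)$ with $k+e$ facilities. Greedy closing halves the excess $e$ but multiplies the cost by a constant. We undo this loss with a procedure that divides the cost by an arbitrarily large constant and multiplies $e$ by only a \emph{fixed} constant.

The procedure may assume that no cheap solution has $k-e$ facilities, since otherwise greedy closing finishes at once. Under this assumption, the optimum is close to a solution of the basic LP, up to a bounded number of facilities per neighborhood. Two tools turn the LP solution into a cheap integral one. The first approximates the closest integer vector in the transportation norm. The second finds a cheap feasible solution near a given set of facilities. We then remove most of the surplus facilities and fall back on the old solution around the rest.

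Several ideas are borrowed. The moves of Lemma~\ref{moves} and their forest decomposition are due to P\'al, Tardos and Wexler~\cite{PTW}; see also~\cite{MP}. A dichotomy between stable instances and instances that tolerate extra centers appears in~\cite{CGLSS} for uncapacitated $k$-median. Our radii resemble those of Mettu and Plaxton~\cite{MPl}. The proof of Theorem~\ref{cvp} uses moat growing~\cite{GW}, the width potential of Gro\ss{} et al.~\cite{Gross}, and classical covering and Lipschitz truncation arguments.

Section~\ref{tools} states the tools, \S\ref{schema} presents the cost reduction, and \S\ref{final} proves Theorem~\ref{main}. Section~\ref{concl} lists open questions. The appendix contains the proofs deferred from \S\ref{tools}.

\section{Problem Statement and Basic Tools}\label{tools}

Let $V=F\cup J$. We write $f(A)=\sum_{i\in A}f(i)$, $\one_A$ for the indicator of $A$, and $\uu_A=\sum_{i\in A}u_i\one_i$. Closed and open balls are denoted by $\Ball$ and $\Ball^\circ$.

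The notation $O(\cdot)$ hides absolute constants. We also use two constants $\eps$ and $\eta$, both reciprocals of integers, and put $C=1/\eps$. The hidden constants do not depend on them. We choose $\eps$ small relative to the hidden constants, and then $\eta$ small relative to $\eps$.

\subsection{Capacitated $k$-Median (CkM)}

For $b\in\mathbb R^V$ with sum zero, $\|b\|$ is the minimum cost of transporting the positive part of $b$ to its negative part. It equals the maximum of $\ip{\phi}{b}$ over $1$-Lipschitz functions $\phi$. An optimal transport can be taken acyclic, and integral if $b$ is integral.

If the sum of $b$ is at most zero, $\|b\|_+$ is the same minimum when the negative part need not be filled. This quantity is monotone and subadditive. For nonnegative vectors $\sigma_i$ we have the standard inequality
\begin{equation}\label{super}
\textstyle\sum_i\big(\|b\|_+-\|b-\sigma_i\|_+\big)\ \ge\ \|b\|_+-\|b-\sum_i\sigma_i\|_+ .
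\end{equation}
It follows by decomposing the difference of the two optimal flows and grouping the paths by the $\sigma_i$ at which they end.

A \emph{load vector} is an $L\in\mathbb R^F$ with $0\le L\le u$ and sum $|J|$. Its cost is $c(L)=\|\one_J-L\|$. A \emph{solution} is a set $S\subseteq F$ of any size with a load vector $L^S$ supported on it. The \emph{slack} of $i\in S$ is $u_i-L^S_i$. Unless loads are specified, they come from an optimal integral assignment $j\mapsto S(j)$, so that $c(S)=\|\one_J-\uu_S\|_+$.

\paragraph*{Normalization.}
We may assume $1\le u_i\le|J|$. If $\OPT=0$, we open the largest facilities at each location. Otherwise we guess a scaling with $n/2<\OPT\le n$, where $n=|V|$, and put $B=2n+2C$. We replace the distance between distinct points by $\min\{\lfloor d\rfloor+1,\Delta\}$, where $\Delta$ is a sufficiently large constant multiple of $B$, chosen last.

We also add $2C$ \emph{dummy sites} at distance $\Delta$ from everything else, and increase $k$ by $2C$. Each site has one client and, at distance $1$, one facility of capacity $2$.

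Now distances are polynomially bounded integers, $|F|\le B$, and there is a solution $S^*$ with $|S^*|\le k$ and $c(S^*)\le B$. It suffices to find a solution with at most $k$ facilities whose cost is a constant multiple of $B$.

\subsection{Meets and Moves}\label{secmoves}

\begin{lemma}\label{pair}
Let $L,L'\ge0$ have equal sums and be supported on $A,A'\subseteq F$. We can compute disjoint pairs $(a,a')\in A\times A'$ and loads $0\le\ell_a\le\max\{L_a,L'_{a'}\}$ such that each element of $A\cap A'$ is paired with itself and
\[
\textstyle\|L-\sum\ell_a\one_a\|+\sum\ell_a\,d(a,a')\le15\,\|L-L'\|.
\]
\end{lemma}

For solutions $A$ and $A'$, their \emph{meet} opens one facility per pair, with load $\ell_a$. It opens $a$ if $\ell_a\le u_a$, and $a'$ otherwise. Its cost is at most $16c(A)+15c(A')$.

Fix a solution $Z$, and let $\bot$ be a symbol with $u_\bot=0$.
\begin{itemize}
\item An \emph{upgrade} $(s,o)$ replaces $s\in Z\cup\{\bot\}$ by $o\notin Z$, where $u_o>u_s$. Its \emph{supply} is $(u_o-u_s)\one_o$. Its \emph{fee} is $u_sd(s,o)$, or $0$ if $s=\bot$.
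\item The slack of each facility of $Z$ is a further supply, with no fee.
\item A \emph{closing} is a change of $Z$ that subtracts some vector $D$ from $\uu_Z$. It comes with an integer \emph{demand} $m\one_v$ and has fee $\|D-m\one_v\|_+$. For example, removing $s$ is a closing with demand $u_s\one_s$ and fee $0$.
\end{itemize}
Closings and upgrades are \emph{compatible} if they change disjoint sets of facilities. A \emph{move} consists of compatible closings and upgrades, together with a routing of the demands to the supplies. It must have at most one closing or route to a single supply. Its \emph{cost} is the routing cost plus the fees. By subadditivity, a move increases $c(Z)$ by at most its cost.

\begin{lemma}\label{moves}
Suppose that compatible closings with positive demands, and upgrades, satisfy
\[
\textstyle\|\one_J+\sum\text{demands}-\uu_Z-\sum\text{supplies of upgrades}\|_+\le Y .
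\]
Then some list of moves uses each closing exactly once and each upgrade at most six times, and has total routing cost at most $2(Y+c(Z))$.
\end{lemma}

To search for moves we use the following known fact~\cite{MVV,CGM}. Given a bipartite multigraph and a constant number of polynomially bounded integer weight functions, one can list all weight vectors of matchings, with witnesses, in randomized polynomial time.

We enumerate the single closing or the single supply of a move. In all our uses the other side is a matching, with a parallel edge for each integer amount routed. This is our only use of randomness, and we assume that all calls succeed.

\begin{lemma}\label{halve}
Let $\omega$ be polynomially bounded positive integer weights on $F$, let $\omega_0$ and $Y$ be numbers, and let $A$ be an unknown solution with $c(A)\le Y$. Call $Z$ \emph{reducible} if the meet $Z'$ of $Z$ and $A$ satisfies
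\[
\textstyle\omega(Z')+6\sum(\omega_o-\omega_s)^+\le\omega_0,
\]
where the sum is over the pairs $(s,o)$ in which $Z'$ opens $o\ne s$.

There is a polynomial-time procedure $\textsc{Halve}(\omega,\omega_0,Y)$ that either fails or reduces $\omega(Z)-\omega_0>0$ to at most half its value. It fails only at a solution that is not reducible. Throughout, $c(Z)+Y$ grows by a factor $O(1)$.
\end{lemma}

\begin{proof}
Let $Z$ be reducible. Take the removals of its unpaired facilities as closings, and the pairs in the sum as upgrades. These pairs have $u_s<\ell_s$, so their fees total $O(c(Z)+Y)$. Apply Lemma~\ref{moves}, and also list each upgrade with $\omega_o<\omega_s$ as a move of its own.

The listed moves decrease the weight by at least $\omega(Z)-\omega_0$ in total, at total cost $O(c(Z)+Y)$. So one of them decreases it by some $g>0$ at cost
\[
O(c(Z)+Y)\cdot\min\{1,\ g/(\omega(Z)-\omega_0)\}.
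\]
The procedure applies such moves and fails if there is none. Let $W$ be the initial value of $\omega(Z)-\omega_0$. Each move multiplies $c(Z)+Y$ by $1+O(\min\{1,g/W\})$, and the values $g$ before the last move sum to less than $W/2$.
\end{proof}

\subsection{Two Rounding Tools}\label{secround}

\begin{theorem}\label{cvp}
Given a finite metric space and a rational vector $b$ with sum zero, we can compute in polynomial time an integer vector $z$ with sum zero such that $\|b-z\|=O(\|b-z^*\|+1)$ for every such integer vector $z^*$.
\end{theorem}

We apply the theorem to a metric on facilities. Let $F$ be partitioned into \emph{classes}. The capacities in a class lie in $(\theta/2,\theta]$, where $\theta$ is the largest of them. Let the numbers $\tau_i$ be polynomially bounded positive multiples of $\eta$, with $|\tau_i-\tau_{i'}|\le\eta\theta\,d(i,i')$ within each class. For $i,i'$ in one class define
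\[
\rho(i,i')=\theta\,d(i,i')+\big\lceil 20\,|\tau_iu_i-\tau_{i'}u_{i'}|/\theta\big\rceil,\qquad\rho(i,\bot)=\tau_i .
\]
Between classes $\rho$ is infinite. Let $\|\cdot\|_\rho$ be the transportation norm of the resulting shortest-path metric on $F\cup\{\bot\}$. A vector in $\mathbb R^F$ is balanced by its $\bot$-coordinate. Inside this norm, sets stand for their indicators.

\begin{lemma}\label{local}
Given $X\subseteq F$, we can compute in polynomial time a solution $Z$ with
\[
c(Z)+\|Z-X\|_\rho=O\big(c(S^*)+\|S^*-X\|_\rho\big).
\]
\end{lemma}

\section{A Cost-Reduction Schema for CkM}\label{schema}

Put $M=B/\eta$. Throughout this section, $e\ge1$ is an integer and $S$ is a given solution with $|S|\le k+e$ and $c(S)\le M$. We assume
\begin{equation}\tag{H}\label{H}
\text{every solution of cost at most $\Gamma M$ has more than $k-e$ facilities,}
\end{equation}
where $\Gamma\ge300$ is an absolute constant fixed in Lemma~\ref{light}. Put $\Lambda=M/e$ and $\kappa=\eps\Lambda$. Note that $|F|\le B\le\kappa e=\eps M$.

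\begin{proposition}\label{refresh}
Under \eqref{H}, algorithm \textsc{Refresh} computes in polynomial time a solution with $k+O(e)$ facilities and cost $O(\eps M)$.
\end{proposition}

\subsection{The Algorithm}

Consider a set $A\subseteq F$ with loads $L$, and a set $W$ of points. A \emph{shift in $W$} consists of amounts $x_{so}\ge0$ for $s\in A\cap W$ and $o\in F\cap W$ with $u_o>u_s$. They must satisfy $\sum_ox_{so}\le L_s$ and $\sum_sx_{so}\le u_o-L_o$. The \emph{cost} of the shift is $\sum x_{so}d(s,o)$. Its \emph{saving} is the sum over $s\in A\cap W$ of
\[
\sigma_s=1-L_s/u_s+\textstyle\sum_ox_{so}(1/u_s-1/u_o)\ \le1 .
\]

Let $\nu$ be the measure that places $d(j,S(j))$ on both $j$ and $S(j)$, for every client $j$. A ball $W$ is \emph{rich} if $S$ has a shift in $W$ with saving at least $C$ and cost at most $\min\{\Lambda,\nu(W)\}$. This can be tested by an LP, and the dummy sites make $V$ rich.

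Let $p(v)$ be the least radius of a rich ball around $v$. Richness is monotone under inclusion, so $p$ is $1$-Lipschitz. It is also positive. Put $\delta(v,w)=\min\{1,d(v,w)/p(v)\}$, and note that $\delta(v,w)\le2\delta(w,v)$. Define prices
\begin{align*}
t(v)&=\min_{0\le a\le1/4}\big[\nu(\Ball^\circ(v,a\,p(v)))+\kappa(1-4a)\big],\\
T(v,\theta)&=1+\big\lfloor\min\{2\kappa,\ t(v)+4\kappa(1-\theta p(v)/\Lambda_1)^+\}\big\rfloor\qquad(\theta=1,2,\dots).
\end{align*}
Here $\Lambda_1=c_1\Lambda$. The absolute constants $c_1$ and $c_2$ come from Lemmas~\ref{light} and~\ref{cheap}. Informally, $t(v)$ is the cost of $S$ near $v$, capped at $\kappa$.

Algorithm \textsc{Refresh} has five steps.
\begin{enumerate}
\item While some $s\in S$ has $u_sp(s)\le\Lambda$, remove one facility from $S$ by Lemma~\ref{step1} and recompute $\nu$ and $p$. From then on $S,\nu,p,t,T$ are fixed.
\item Put $\hat t_i=T(i,u_i)$. Find a load vector $L$ with $c(L)\le B$ that minimizes $\sum_i\hat t_iy_i$, where $y_i=L_i/u_i$.
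\item For $\xi\in[0,1)$, form classes by the value of $\lfloor\xi+\log_2u_i\rfloor$. Put $\omega_i=T(i,\theta)$, where $\theta$ belongs to the class of $i$, and $\tau_i=\eta\omega_i$. Round $y$ to $z$ by Theorem~\ref{cvp} in the norm $\|\cdot\|_\rho$. Find $X\subseteq F$ minimizing $\|X-z\|_\rho$ by a minimum-cost flow, and obtain $Z$ from Lemma~\ref{local}.
\item Put $\omega_0=t(S)+c_2\kappa e$. Apply $\textsc{Halve}(\omega,\omega_0,B)$ until $\omega(Z)\le\omega_0+\kappa e$. Run Steps 3 and 4 for each of the at most $|F|+1$ partitions into classes, and keep a successful run with $c(Z)\le\eps M$.
\item Replace $Z$ by $S$ around the surplus facilities of $Z$ (Lemma~\ref{patch}), and clean the result (Lemma~\ref{clean}).
\end{enumerate}

\subsection{Properties of \textsc{Refresh}}

\paragraph*{Turning savings into slack.}

\begin{lemma}\label{slack}
Suppose $A$ has a shift in $W$ with saving $\Sigma\ge6$ and cost $\gamma$. Let $u_{\min}$ be the least capacity in $A\cap W$. Among the pairs of the shift we can find compatible upgrades, with total fee at most $6\gamma/\Sigma$, after which the open facilities in $W$ have total slack at least $u_{\min}$.
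\end{lemma}

\begin{proof}
Assume that the present slack is below $u_{\min}$. Then the terms $1-L_s/u_s$ contribute at most $1$ to $\Sigma$, and so do the pairs with $o\in A$. The pairs with $d(s,o)>(3\gamma/\Sigma)(1/u_s-1/u_o)$ contribute at most $\Sigma/3$. The remaining pairs therefore contribute at least $2$, and each has fee at most $(3\gamma/\Sigma)(1-u_s/u_o)$.

If one of them has $u_o\ge2u_s$, use it alone. Otherwise $x_{so}/(2u_s)$ is a fractional matching of weight at least $1$ under the weights $1-u_s/u_o$. So there is a matching of weight between $1$ and $2$. It suffices, because $u_o-u_s\ge u_{\min}(1-u_s/u_o)$.
\end{proof}

\begin{lemma}\label{step1}
Each iteration of Step 1 can remove a facility at cost at most $3\Lambda$. After Step 1 we have $c(S)\le7M$, and $u_sp(s)>\Lambda$ for all $s\in S$.
\end{lemma}

\begin{proof}
Let $a\in S$ have the least capacity in $\Ball(s,p(s))$. The shift of this ball, without $a$, saves at least $C-1$. Apply Lemma~\ref{slack} to $S\setminus\{a\}$ and move the load of $a$ to the slack. This costs at most $\Lambda+2u_ap(s)\le3\Lambda$. By \eqref{H} there are fewer than $2e$ iterations.
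\end{proof}

Scan the points by increasing $p$. Call $v$ a \emph{reservoir} if $\Ball(v,3p(v))$ is disjoint from the corresponding balls of earlier reservoirs. For a reservoir put
\[
W_v=\Ball(v,2p(v)),\qquad\chi_v(w)=\min\{1,(2-d(v,w)/p(v))^+\}.
\]
Every point $w$ has a reservoir $v'$ with $p(v')\le p(w)$ and $d(w,v')\le6p(w)$. We \emph{attach} $w$ to $v$ if $w\in W_v$, and to $v'$ if $w$ lies in no $W_v$. If $w\in W_v$ and $v\ne v'$, then $p(v)<d(w,v')$. Hence a point $w$ attached to $v$ always has $p(v)\le6p(w)$ and $d(w,v)\le12p(w)$.

\begin{lemma}\label{clean}
Let $H$ be a solution, $K\subseteq H$, $\lambda>0$, and $P=\sum_{i\in H\setminus K}L^H_ip(i)$. Let $n_1$ count the reservoirs with $\chi_v(S)-\chi_v(K)>C/2$, and let $n_2$ count the $i\in H$ with $u_ip(i)\le\lambda$. We can compute a solution of cost $c(H)+O(P+\eps(M+c(H)))$ and size at most
\[
|K|+n_1+2n_2+O\big((P+M+c(H))/\lambda\big).
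\]
\end{lemma}

\begin{proof}
Apply to $L^S$ the shifts of the rich balls $\Ball(v,p(v))$ of all reservoirs. This gives a load vector $\bar L$ of cost $O(M)$ with $\sum_i\chi_v(i)\bar L_i/u_i\le\chi_v(S)-C$ for each $v$.

Let $x$ be the part with senders in $K$ of an optimal transport from $L^H$ to $\bar L$. Let $\gamma_v$ be its cost over senders in $W_v$, and let $P_v$ be the part of $P$ attached to $v$. Call $v$ \emph{good} if it is not counted in $n_1$, no facility of $W_v$ is counted in $n_2$, $\gamma_v\le\lambda$, and $P_v\le\lambda/18$. At most $n_1+n_2+O((P+M+c(H))/\lambda)$ reservoirs are not good.

Let $v$ be good. All capacities in $K\cap W_v$ exceed $\lambda/(3p(v))$, and
\[
\frac C2\le\sum_{s\in K}\chi_v(s)\Big(1-\frac{L^H_s}{u_s}\Big)+\sum x_{so}\Big(\frac{\chi_v(s)}{u_s}-\frac{\chi_v(o)}{u_o}\Big).
\]
The last bracket is nonpositive if $s\notin W_v$. Otherwise it is at most $\chi_v(o)(1/u_s-1/u_o)^++3d(s,o)/\lambda$. So $K$ has a shift in $W_v$ with saving at least $C/2-3$ and cost at most $\gamma_v$.

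Lemma~\ref{slack} creates slack $\lambda/(3p(v))$ for a fee $O(\eps\gamma_v)$. The facilities of $H\setminus K$ attached to $v$ carry a load of at most $6P_v/p(v)\le\lambda/(3p(v))$. We remove them and send this load to the slack, at cost $O(P_v)$. They include all of $(H\setminus K)\cap W_v$, so the upgrades cause no conflict.

At any other reservoir, consider the attached facilities of $H\setminus K$. Leave those counted in $n_2$ unchanged. Sort the rest by increasing $p$, and cut the list greedily into at most $1+2P_v/\lambda$ groups, each a singleton or with $\sum L^H_ip(i)\le\lambda$. The first facility of a group can serve the whole group. This also costs $O(P_v)$.
\end{proof}

\paragraph*{Consequences of \eqref{H}.}
The next two lemmas show that cheap solutions nearly agree at the scale $p$.

\begin{lemma}\label{light}
For suitable absolute constants $c_1\in(0,1]$ and $\Gamma$, every solution $A$ with $|A|\le k+e$ and $c(A)\le300M$ has $O(e)$ facilities with $L^A_ip(i)\le\Lambda_1$.
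\end{lemma}

\begin{proof}
Let $W$ be a set of $m$ such facilities. Let $g$ be the load that $S$ receives from the demand that $A$ serves at $W$, and put $L'=L^S-g$. Since $p$ is $1$-Lipschitz, $\sum_s g_sp(s)\le m\Lambda_1+O(M)$.

Apply Lemma~\ref{pair} to $S$ with loads $L'$ and to $A\setminus W$. Let $U\subseteq S$ be the unpaired facilities, and put $\ell_s=0$ on $U$. Then $|U|\ge m-2e$.

Take an optimal transport from $L'$ to $\ell$; it costs $O(M)$. At each receiver $s$, cancel $\min\{g_s,\ell_s-L'_s\}$ units of inflow. Apply the remaining transport to $L^S$. A receiver now has load $\max\{\ell_s,L^S_s\}$, and any other $s$ has load at most $L^S_s$. A facility $s\in U$ holds only $g_s$ and its cancelled outflow. So the sum over $U$ of load times $p$ is $P=O(m\Lambda_1+M)$.

Replace $s$ by its partner $s'$ whenever its load exceeds $u_s$. This gives a solution $H$ of cost $O(M)$. Replaced facilities have $\ell_s>u_s>\Lambda/p(s)$, so $\sum d(s,s')/p(s)=O(e)$ over them.

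Apply Lemma~\ref{clean} with $K=H\setminus U$ and $\lambda=\Lambda/2$. Only replacements with $d(s,s')\ge p(s)/2$ count in $n_2$, so $n_2=O(e)$. Also $\sum_v(\chi_v(S)-\chi_v(K))^+\le|U|+O(e)$, so $n_1\le|U|/2+O(e)$. The resulting solution has cost $O(M+m\Lambda_1)$ and size at most
\[
k-m/2+O(e+c_1m).
\]
Choose $c_1$ so that this is at most $k-m/4+O(e)$. Then fix $m$ as a multiple of $e$ that makes it at most $k-e$. The cost is $O(M)$, which contradicts \eqref{H} for $\Gamma$ large enough.
\end{proof}

\begin{lemma}\label{coarse}
Let $A,A'$ be solutions of cost at most $7M$, one of which has at most $k+e$ facilities. Their meet has more than $k-e$ pairs, and $\sum\delta(a,a')=O(e)$ over these pairs. It opens $O(e)$ facilities with $u_ip(i)\le\Lambda_1$.
\end{lemma}

\begin{proof}
Apply \eqref{H} and Lemma~\ref{light} to the meet. All but $O(e)$ pairs satisfy $\delta(a,a')\le2\ell_ad(a,a')/\Lambda_1$, and $\sum\ell_ad(a,a')=O(M)$.
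\end{proof}

\paragraph*{The prices.}

\begin{lemma}\label{prices}
The prices satisfy the following.
\begin{enumerate}
\item[(a)] $t(v)\le\min\{\kappa,\nu(\Ball(v,p(v)/4))\}$. If $t(v)<\kappa/2$, then $\nu(\Ball^\circ(v,p(v)/8))\le t(v)$.
\item[(b)] $|t(v)-t(w)|\le10\kappa\,\delta(v,w)$.
\item[(c)] $T$ is nonincreasing in $\theta$, and $|T(v,\theta)-T(w,\theta)|\le\theta\,d(v,w)$.
\item[(d)] $t(v)\le T(v,\theta)\le2\kappa+1$. If $\theta p(v)\ge\Lambda_1$, then $T(v,\theta)\le t(v)+1$. If $\theta p(v)\le\Lambda_1/2$, then $T(v,\theta)\ge t(v)+\kappa$.
\item[(e)] $\hat t(S^*)\le t(S)+O(\kappa e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (d) follow from the definitions.

For (b), let $a$ attain $t(v)$ and put $a'=a-\frac54d(v,w)/p(w)$. If $a'\ge0$, then $\Ball^\circ(w,a'p(w))\subseteq\Ball^\circ(v,ap(v))$. If $a'<0$, use $t(w)\le\kappa$. In both cases $t(w)-t(v)\le5\kappa\,\delta(w,v)$.

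For (c), if $\theta p\le\Lambda_1/2$ at both points, the two values agree. Otherwise (b) shows that the expressions inside the floor differ by at most $24\kappa\theta\,d(v,w)/\Lambda_1\le\theta\,d(v,w)$, which is an integer.

For (e), Lemma~\ref{light} gives $\hat t(S^*)\le t(S^*)+O(\kappa e)$. Lemma~\ref{coarse} and (b) give $t(S^*)\le t(S)+O(\kappa e)$.
\end{proof}

\begin{lemma}\label{tight}
Every load vector $L'$ satisfies $t(S)-\sum_it(i)L'_i/u_i\le O(C(M+c(L')))$.
\end{lemma}

\begin{proof}
Let $x$ be an optimal transport from $L^S$ to $L'$. The left side equals
\[
\textstyle\sum_{s\in S}t(s)(1-L^S_s/u_s)+\sum x_{so}\big(t(s)/u_s-t(o)/u_o\big).
\]
The last bracket is at most $t(s)(1/u_s-1/u_o)^++|t(s)-t(o)|/u_s$. Since $u_sp(s)>\kappa$, the second term is $O(d(s,o))$, and so is the first when $d(s,o)>p(s)/4$.

Keep only the pairs with $u_o>u_s$ and $d(s,o)\le p(s)/4$. They form a shift. Let $\sigma_s$ and $\gamma_s$ be its saving and cost at $s$. It remains to bound $\sum_s t(s)\sigma_s$.

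The facilities with $\gamma_s>t(s)\sigma_s/(2C)$ contribute at most $2C\sum_s\gamma_s$. Let $S'$ consist of the others. For a point $w$, let $S_w=\{s\in S':d(s,w)\le p(s)/4\}$. For $s\in S_w$, the ball $\Ball(s,p(s)/4)$ lies in $W=\Ball(w,2p(w)/3)$, so $t(s)\le\min\{\Lambda,\nu(W)\}$.

If $\sigma(S_w)\ge C$, a subset of $S_w$ with saving between $C$ and $C+1$ would make $W$ rich. This contradicts the definition of $p(w)$. Hence $\sum_{s\in S'}t(s)\sigma_s\le\sum_w\nu(w)\sigma(S_w)\le C\nu(V)=O(CM)$.
\end{proof}

\paragraph*{The cost of $Z$.}

\begin{lemma}\label{close}
For some $\xi$ we have $\|S^*-y\|_\rho=O(CB)$.
\end{lemma}

\begin{proof}
Let $x$ be an optimal transport from $L^{S^*}$ to the vector $L$ of Step 2. It costs at most $2B$. With $\alpha_s=1-L^{S^*}_s/u_s$ we have
\begin{equation}\label{diff}
\textstyle\one_{S^*}-y=\sum_{s\in S^*}\alpha_s\one_s+\sum x_{so}(\one_s/u_s-\one_o/u_o).
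\end{equation}
Put $D_{so}=\hat t_s/u_s-\hat t_o/u_o$. Call a pair \emph{up} if $u_o>u_s$ and \emph{down} otherwise. Applying only the up pairs to $L^{S^*}$ gives a load vector of cost at most $3B$. By Lemmas~\ref{prices}(e) and~\ref{tight},
\[
\textstyle\sum_s\hat t_s\alpha_s+\sum_{\rm up}x_{so}D_{so}\le O(CM).
\]
The optimality of $L$ gives $-\sum_{\rm down}x_{so}D_{so}\le\sum_{\rm up}x_{so}D_{so}$.

Name the two ends of a pair $a$ and $b$, with $u_a\le u_b$, and put $m_{so}=\hat t_a(1/u_a-1/u_b)$. Lemma~\ref{prices}(c) gives $\hat t_b\le\hat t_a+u_ad(a,b)$. Hence $m_{so}\le D_{so}+d(s,o)$ for up pairs, and $m_{so}\le-D_{so}+d(s,o)$ for down pairs. Therefore
\begin{equation}\label{mismatch}
\textstyle\sum_s\hat t_s\alpha_s+\sum x_{so}m_{so}=O(CM).
\end{equation}

Since $\tau\le\eta\hat t$, we have $\|\one_a/u_a-\one_b/u_b\|_\rho\le\eta m_{so}+\|\one_a-\one_b\|_\rho/u_b$. If $a$ and $b$ share a class, then $\rho(a,b)=O(\theta d(a,b)+\tau_a(u_b-u_a)/\theta)$. For uniform $\xi$ they are separated with probability at most $2(1-u_a/u_b)$, and then we use $\tau_a+\tau_b\le\eta(2\hat t_a+u_ad(a,b))$.

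So the expected norm of $\one_s/u_s-\one_o/u_o$ is $O(\eta m_{so}+d(s,o))$. By \eqref{diff} and \eqref{mismatch}, the expectation of $\|S^*-y\|_\rho$ is $O(\eta CM+B)=O(CB)$.
\end{proof}

\begin{lemma}\label{cheap}
For a suitable absolute constant $c_2$, Step 4 succeeds with $c(Z)\le\eps M$.
\end{lemma}

\begin{proof}
Take $\xi$ from Lemma~\ref{close}. Then $\|X-S^*\|_\rho\le2\|z-S^*\|_\rho=O(CB)$. So Step 3 gives $c(Z)+\|Z-S^*\|_\rho=O(CB)$. The function $\tau$, extended by $\tau_\bot=0$, is $1$-Lipschitz for $\rho$. Thus $\omega(Z)\le\omega(S^*)+O(CB/\eta)\le t(S)+O(CM)$.

Every solution of cost at most $M$ is reducible with $A=S^*$. Indeed, by Lemmas~\ref{coarse} and~\ref{prices}, its meet with $S^*$ has weight at most $t(S^*)+O(\kappa e)\le t(S)+O(\kappa e)$. The same lemmas give $\sum(\omega_o-\omega_s)^+=O(\kappa e)$. This fixes $c_2$.

Since $\kappa e=\eps M$, Step 4 needs $O(\log C)$ calls to \textsc{Halve}. The cost stays below $C^{O(1)}B=C^{O(1)}\eta M$, which is at most $\eps M$ by the choice of $\eta$.
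\end{proof}

\paragraph*{Removing the surplus.}
The solution $Z$ may still have many surplus facilities where $t$ is small. At these places $S$ is cheap, so we use $S$ instead.

\begin{lemma}\label{patch}
We can compute a solution $H$ and a set $K\subseteq H$ such that, in the notation of Lemma~\ref{clean} with $\lambda=\Lambda_1/4$,
\[
|K|\le k+O(e),\qquad n_1+n_2=O(e),\qquad c(H)+P=O(\eps M).
\]
\end{lemma}

\begin{proof}
Pair $S$ with $Z$ as in their meet, and let $E\subseteq Z$ be the unpaired facilities. By Lemma~\ref{coarse}, at most $2e$ facilities of $S$ are unpaired, and $t(Z\setminus E)\ge t(S)-O(\kappa e)$. Since $\omega(Z)\le t(S)+O(\kappa e)$, we obtain
\[
t(E)+\textstyle\sum_{i\in Z}(\omega_i-t(i))=O(\kappa e).
\]
We will have $H\subseteq S\cup Z$, so Lemmas~\ref{step1} and~\ref{prices}(d) give $n_2=O(e)$.

Let $E_1=\{v\in E:t(v)<\kappa/2\}$. Then $|E\setminus E_1|=O(e)$. The set $I^+=\bigcup_{v\in E_1}\Ball^\circ(v,p(v)/8)$ has $\nu(I^+)\le t(E)=O(\eps M)$.

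Choose $a$ uniformly in $(0,1/16)$ and put
\[
I=\textstyle\bigcup_{v\in E_1}\Ball^\circ(v,a\,p(v)),\qquad K=(S\cap I)\cup(Z\setminus I),\qquad H=K\cup Z .
\]
The set $I$ is a sublevel set of $h(w)=\min\{1/16,\min_{v\in E_1}d(w,v)/p(v)\}$, and $|h(w)-h(w')|=O(\delta(w,w'))$. So $I$ separates $w$ from $w'$ with probability $O(\delta(w,w'))$. By Lemma~\ref{coarse} it separates $O(e)$ pairs in expectation. Every other pair contributes exactly one facility to $K$, and $E_1\subseteq I$. Hence, in expectation, $(|K|-k)^+=O(e)$ and $n_1\le\sum_v(\chi_v(S)-\chi_v(K))^+=O(e)$.

To define the loads, draw an arc $Z(j)\to S(j)$ for each client $j$. Decompose the arcs into cycles and into paths that start where $L^Z>L^S$ and end where $L^S>L^Z$. On each path, take the maximal final segment whose heads all lie in $I$, and assign its clients as in $S$. Assign all other clients as in $Z$. Loads grow only at the ends of paths, and at most to $L^S$. So $H$ is a solution, and $c(H)\le c(Z)+\nu(I)$.

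A facility $i\in H\setminus K=(Z\setminus S)\cap I$ keeps one client for each path that starts at $i$ and leaves $I$. Let $j$ be the first arc of this path that leaves $I$. Then $p(i)$ is at most $p(Z(j))$ plus the length of the arcs before $j$. Over all paths, these earlier arcs have length at most $c(Z)+\nu(I)$.

An arc $j$ can leave $I$ only if $h(Z(j))<1/16$. Its expected contribution to $P$ is then
\[
O\big(\min\{p(Z(j)),\ d(Z(j),S(j))\}\big).
\]
If $j\in I^+$, this is $O(d(j,Z(j))+\nu(j))$. Otherwise $p(Z(j))\le17\,d(j,Z(j))$. So the expectation of $P$ is $O(c(Z)+\nu(I^+))=O(\eps M)$.

By Markov's inequality, one of the at most $|V|+1$ possible sets $I$ meets all the bounds.
\end{proof}

Lemmas~\ref{patch} and~\ref{clean} together prove Proposition~\ref{refresh}.

\section{An $O(1)$-Approximation without Augmentation}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
We maintain an integer $e$ and a solution $S$ with $|S|\le k+e$ and $c(S)\le M$. Initially $S=F$ and $e=(|F|-k)^+$. If $e=0$, we output $S$.

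Otherwise we run $\textsc{Halve}(\one,k-e,\Gamma M)$ with unit weights on a copy of $S$, unless $|S|\le k$ already. If it succeeds, the result has at most $k$ facilities and cost $O(M)$, and we output it.

Suppose that it fails. If some solution $A$ had $|A|\le k-e$ and $c(A)\le\Gamma M$, every solution would be reducible. So \eqref{H} holds, and Proposition~\ref{refresh} gives a solution with $k+O(e)$ facilities and cost $O(\eps M)$.

Now apply $\textsc{Halve}(\one,k,B)$, which cannot fail because we may take $A=S^*$. After $O(1)$ calls there are at most $k+\lfloor e/2\rfloor$ facilities, and the cost is $O(\eps M+B)=O(\eps M)$. The hidden constant does not depend on $\eps$, so this cost is at most $M$. We continue with $\lfloor e/2\rfloor$ in place of $e$.

After $O(\log|F|)$ rounds we output a solution with at most $k$ facilities and cost $O(M)=O(B/\eta)$.
\end{proof}

\section{Conclusion}\label{concl}

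Augmentation is not needed for a constant ratio in CkM. A moderate constant, or a direct LP relaxation with bounded integrality gap, would be the natural next step.

Our arguments use the triangle inequality along long paths, so they do not cover capacitated $k$-means. They also rely on all facilities counting equally toward $k$. In view of the gap between weighted and unweighted vertex cover with hard capacities, it would be interesting to know whether a constant ratio is possible under a knapsack constraint.

\begin{thebibliography}{99}\small
\bibitem{ABMMW} M. Adamczyk, J. Byrka, J. Marcinkowski, S. M. Meesum, M. W\l odarczyk. Constant-factor FPT approximation for capacitated $k$-median. ESA 2019.
\bibitem{ASS} H.-C. An, M. Singh, O. Svensson. LP-based algorithms for capacitated facility location. SIAM J. Comput., 2017.
\bibitem{BGG} M. Bansal, N. Garg, N. Gupta. A 5-approximation for capacitated facility location. ESA 2012.
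\bibitem{BRU} J. Byrka, B. Rybicki, S. Uniyal. An approximation algorithm for uniform capacitated $k$-median problem with $1+\epsilon$ capacity violation. IPCO 2016.
\bibitem{CGM} P. Camerini, G. Galbiati, F. Maffioli. Random pseudo-polynomial algorithms for exact matroid problems. J. Algorithms, 1992.
\bibitem{CGTS} M. Charikar, S. Guha, \'E. Tardos, D. Shmoys. A constant-factor approximation algorithm for the $k$-median problem. STOC 1999.
\bibitem{CMD} K. Cheng, G. Mo, H. Ding. Constant-factor approximation for capacitated clustering in low dimension with $(1+\eps)k$ centers. arXiv:2610.40625.
\bibitem{CN} J. Chuzhoy, J. Naor. Covering problems with hard capacities. SIAM J. Comput., 2006.
\bibitem{CR} J. Chuzhoy, Y. Rabani. Approximating $k$-median with non-uniform capacities. SODA 2005.
\bibitem{CGLSS} V. Cohen-Addad, F. Grandoni, E. Lee, C. Schwiegelshohn, O. Svensson. A $(2+\eps)$-approximation algorithm for metric $k$-median. STOC 2025.
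\bibitem{CL} V. Cohen-Addad, J. Li. On the fixed-parameter tractability of capacitated clustering. ICALP 2019.
\bibitem{DaiLi} H. Dai, S. Li. Simpler algorithms for capacitated $k$-median with $(1+\epsilon)$-violations using new inequalities. arXiv:2610.23348.
\bibitem{DL} G. Demirci, S. Li. Constant approximation for capacitated $k$-median with $(1+\epsilon)$-capacity violation. ICALP 2016.
\bibitem{GW} M. Goemans, D. Williamson. A general approximation technique for constrained forest problems. SIAM J. Comput., 1995.
\bibitem{Gross} M. Gro\ss, A. Gupta, A. Kumar, J. Matuschke, D. Schmidt, M. Schmidt, J. Verschae. A local-search algorithm for Steiner forest. ITCS 2018.
\bibitem{Kao} M.-J. Kao. Iterative partial rounding for vertex cover with hard capacities. SODA 2017.
\bibitem{KTL} M.-J. Kao, H.-L. Tu, D. T. Lee. $O(f)$ bi-approximation for capacitated covering with hard capacities. arXiv:1609.02640.
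\bibitem{Li15} S. Li. On uniform capacitated $k$-median beyond the natural LP relaxation. SODA 2015.
\bibitem{Li16} S. Li. Approximating capacitated $k$-median with $(1+\epsilon)k$ open facilities. SODA 2016.
\bibitem{MP} M. Mahdian, M. P\'al. Universal facility location. ESA 2003.
\bibitem{MPl} R. Mettu, C. G. Plaxton. The online median problem. SIAM J. Comput., 2003.
\bibitem{MVV} K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. Combinatorica, 1987.
\bibitem{PTW} M. P\'al, \'E. Tardos, T. Wexler. Facility location with nonuniform hard capacities. FOCS 2001.
\bibitem{Wong} S. C.-W. Wong. Tight algorithms for vertex cover with hard capacities on multigraphs and hypergraphs. SODA 2017.
\end{thebibliography}

\appendix

\section{Meets and Moves}

\begin{proof}[Proof of Lemma~\ref{pair}]
Root each tree of an optimal acyclic transport from $L$ to $L'$. Each facility $i$ with $L_i\ne L'_i$ gives an \emph{item} of mass $|L_i-L'_i|$, with the sign of $L_i-L'_i$. A facility of $A\cap A'$ is paired with itself and gets the initial load $\min\{L_i,L'_i\}$. Its item is \emph{settled}.

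Process the nodes bottom-up. A node holds its own item and those passed up by its children. It applies the following rules as long as possible, preferring the first.
\begin{enumerate}
\item If a settled item and an item of opposite sign are present, cancel the smaller of their masses from both. Add this amount to the load of the pair of that settled item.
\item If both signs are present and their total masses are within a factor of $2$, take the item of each sign whose origin is nearest in the tree. Pair these two facilities and settle the heavier item. Cancel it, as in the first rule, against its partner and then against other items.
\end{enumerate}
Items of mass zero disappear, and the rest go to the parent. Clearly $\ell_a\le\max\{L_a,L'_{a'}\}$.

When neither rule applies, the total mass is at most three times the absolute net mass, which is the flow on the parent edge. Nothing remains at a root. Hence all mass is cancelled, and it travels a total distance of at most $3\|L-L'\|$.

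Suppose the second rule settles an item of mass $m$. Then $\ell_a\le m$, and at least $m/2$ is cancelled at once against items that have travelled at least as far as its partner. Thus $\sum\ell_ad(a,a')\le6\|L-L'\|$. Sending each cancelled unit from its origin in $A$ to the first member of the pair that received it costs at most $9\|L-L'\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{moves}]
By subadditivity, the demands can be transported into the slack and the supplies of the upgrades at cost at most $Y+c(Z)$. Take an acyclic integral transport and root each tree at a supply. For a closing $q$, let $m_q$ be its demand and $f_q$ its flow to its parent. Consider the children of a supply $o$.

The children with $f_q>m_q/2$ have total demand at most twice the size of $o$. In any order, the longest prefix that fits into $o$ forms one move. The next child forms a move along its own transport edges. The remaining ones fit into $o$ and form a third move.

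Sort the other children as $q_1,\dots,q_r$ by increasing $f_q$. The last one uses its own transport edges. For $i<r$, the move of $q_i$ uses its own child edges and sends the remaining $f_{q_i}$ units to the children of $q_{i+1}$. They fit, because $f_{q_i}\le f_{q_{i+1}}\le m_{q_{i+1}}-f_{q_{i+1}}$.

A supply is used at most four times as a parent and twice as a child. By the triangle inequality, each transport edge is charged at most twice its cost.
\end{proof}

\section{Rounding in the Transportation Norm}

We prove Theorem~\ref{cvp}. The notation is local to this section, and $(V,d)$ is the given metric space. Let $f$ be an optimal transport for $b-z^*$, of cost $\OPT=\sum_ef_ed(e)$. For $h\ge0$, let $[\phi]_h$ denote $\phi$ truncated pointwise to $[-h,h]$.

\paragraph*{Sparse vectors.}
Let $D$ be a pseudometric and $G\subseteq V$. A \emph{bump} of radius $s$ at $v$ is a function $\phi$ that is $1$-Lipschitz for $D$, vanishes on $G$, and satisfies $|\phi|\le(s-D(v,\cdot))^+$. A vector $x$ is \emph{$(D,G,r)$-sparse} if $\ip{\phi}{x}\le s/144$ for every bump of radius $s\le r$.

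For $W\subseteq V\setminus G$, let $|x|_W$ be the maximum of $\ip{\phi}{x}$ over $1$-Lipschitz $\phi$ that vanish outside $W$ and have $|\phi|\le r/6$. For an integer vector $w$, flow integrality shows that $|w|_W$ is the least cost of a system of \emph{segments} $\one_a-\one_{a'}$ and \emph{singles} $\pm\one_a$ whose sum agrees with $w$ on $W$. A segment costs $D(a,a')$ and a single costs $r/6$.

\begin{lemma}\label{sparse}
If $x$ is $(D,G,r)$-sparse and $w$ is an integer vector, then $|x|_W\le5\,|x-w|_W$.
\end{lemma}

\begin{proof}
Let $\phi$ attain $|x|_W$, and fix an optimal system for $w$. Let $D'$ be $D$ with the segments contracted. Let $Y$ consist of $V\setminus W$ and the points of the singles. Put
\[
\phi_1(v)=\min_a\big(\phi(a)+2D'(a,v)\big),\qquad\phi'=[\phi_1]_{2D'(\cdot,Y)} .
\]
Then $\ip{\phi'}{w}=0$, and $\phi'/2$ is admissible for $|\cdot|_W$. So $\ip{\phi'}{x}\le2|x-w|_W$.

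The function $\psi=\phi-\phi'$ is $3$-Lipschitz and vanishes outside $W$. It satisfies $|\psi|\le\max\{\phi-\phi_1,\ |\phi|-2D'(\cdot,Y)\}$. So if $\psi(v)\neq0$, there are a point $a$ and a radius $s_v$ with
\[
|\psi(v)|\le s_v-2D'(a,v),
\]
where either $s_v=\min\{D(a,v),r/3\}$, or $a$ carries a single and $s_v=r/6$.

Follow a $D'$-shortest path from $v$ to $a$ until it reaches $a$ or is at $D$-distance at least $s_v$ from $v$. Since $D'(a,v)<s_v/2$, the segments and singles that meet $\Ball_D(v,s_v)$ cost at least $s_v/2$.

Select disjoint balls $\Ball_D(v_i,s_i)$ among these, greedily by decreasing radius. Then $\sum s_i\le4|w|_W$ and $|\psi|\le\max_i(3s_i-D(v_i,\cdot))^+$. Let $h_i$ be the maximum of the first $i$ of these functions, with $h_0=0$. Then $\psi=\sum_i([\psi]_{h_i}-[\psi]_{h_{i-1}})$, and the $i$th term is $6$ times a bump of radius $3s_i\le r$. Hence
\[
\ip{\psi}{x}\le\tfrac{72}{144}|w|_W\le\tfrac12\big(|x|_W+|x-w|_W\big).
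\]
Adding the two bounds proves the lemma.
\end{proof}

\paragraph*{The algorithm.}
We maintain an integer vector $z$, a radius $r$, and a partition of $V$ into \emph{active} and \emph{retired} parts. Let $G$ be the union of the active parts. Let $D$ be $d$ with each retired part contracted, and let $\bar D$ be $d$ with every part contracted. The invariant is that $b-z$ is $(D,G,r)$-sparse.

Initially the parts are active singletons, $z=\lfloor b\rfloor$, and $r$ is below both $1/|V|$ and the least distance. A step puts $R=100r$ and does the following.
\begin{enumerate}
\item Call $v$ \emph{dense} if some bump at $v$ of radius at most $R$ violates sparsity. This is tested by linear programming. Let $G'$ be the set of points within $D$-distance $R$ of $G$ or of a dense point. Then $b-z$ is $(D,G',R)$-sparse.

Split $G'$ into \emph{clusters}, the finest partition that keeps together each active part and any two points within $D$-distance $200R$.
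\item For a cluster $A$, put $W_A=\{v:D(v,A)\le60R\}$. An \emph{$A$-test} is a function with $|\phi|\le R$ that is $1$-Lipschitz for $D$, constant on $A$, and zero outside $W_A$. Add to $z$, at one point of $A$, an integer $n_A$ that minimizes the maximum of $\ip{\phi}{b-z}$ over $A$-tests. Let $\mu(A)$ be this minimum.
\item Form the part $P_A=\{v:D(v,A)\le\varrho\}$ for some $\varrho\in[2R,3R]$. If $\mu(A)>R/2000$, it is active and $\varrho=2R$. Otherwise it is retired, and $\varrho$ is chosen as follows.
\end{enumerate}

By duality there are flows $g_e\ge0$ and a vector $q$ with $\sum g_eD(e)+R\sum|q_v|=\mu(A)$ such that, for all $A$-tests,
\[
\textstyle\ip{\phi}{b-z}=\sum_{e=(v,v')}g_e(\phi(v)-\phi(v'))+\ip{\phi}{q}.
\]
Call $D(v,A)$ the level of $v$. Let $m$ be the measure on levels that puts $g_eD(e)$ at the lower level of each edge $e$. Choose $\varrho$ so that the flow crossing level $\varrho$ is at most $3\mu(A)/R$, and $m((\varrho,\varrho+s])\le3s\mu(A)/R$ for all $s>0$. By Markov's inequality and the rising sun lemma, each condition excludes a set of measure at most $R/3$.

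This restores the invariant with radius $R$. A bump for the new metric whose open ball meets no newly retired part is a bump for $(D,G')$, and is unaffected by the change of $z$. A bump of radius $s$ whose ball meets a newly retired $P_A$ is an $A$-test. It is constant on $P_A$ and zero beyond level $\varrho+2s$. Its value is therefore at most $(1+6+6)s\mu(A)/R\le s/144$.

We stop after the first step with $R\ge18\operatorname{diam}(V)$. In this step, either there is no cluster, or $V$ is a cluster with $\mu(V)=0$. So no active part remains. Sparsity for the constant bumps $\pm R/2$ shows that $z$ has sum zero. The number of steps is polynomial in the input length.

\paragraph*{Charging to the optimum.}
Let $R_t$ be the radius of step $t$. The \emph{anchors} of the step are one point of each part that is active at its start, and a maximal set of dense points at mutual $D$-distance above $2R_t$. Let $a_t$ be their number.

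Let $\vol_t=\sum f_e\min\{d(e),R_t\}$, summed over the edges $e$ with the following two properties.
\begin{itemize}
\item The ends of $e$ lie in different parts at the start of step $t$.
\item One end lies within $D$-distance $R_t$ of $G'$, or in some $W_A$ whose part $P_A$ is active.
\end{itemize}

\begin{lemma}\label{charge}
$\sum_t\big(\vol_t+a_tR_t+\sum_A\mu(A)\big)=O(\OPT+1)$, where $A$ ranges over the clusters of step $t$.
\end{lemma}

\begin{proof}
The contributions of an edge $e$ at steps with $R_t<d(e)$ form a geometric sum. Once $e$ is counted with $R_t\ge d(e)$, its ends share a part after this step or the next. Hence $\sum_t\vol_t=O(\OPT)$.

Fix a step, let $z$ be the vector at its start, and put $w=z^*-z$. For a cluster $A$, let $v_A$ be the sum of $f_e\min\{d(e),R\}$ over edges that join different parts and meet $W_A$. Apply Lemma~\ref{sparse} to $(D,G',R)$ and $W=W_A\setminus A$. It gives $|w|_W\le6|b-z^*|_W\le6v_A$.

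Let $n$ be the sum over $A$ of $w$ minus its optimal system. Every $A$-test with value $\phi_A$ on $A$ has $\ip{\phi}{w}-n\phi_A\le6|w|_W$. Hence $\mu(A)=O(v_A)$. So the clusters that stay active have $\sum\mu(A)=O(\vol_t)$. Each has $\mu(A)>R/2000$, which pays for its anchor in the next step.

A dense anchor $v$ has a violating bump of radius above $r$. Dividing it by $600$ gives $|b-z|_W=\Omega(R)$ for $(D,G,r)$ and $W=\Ball_D(v,R)\setminus G$. By Lemma~\ref{sparse}, the edges meeting $W$ contribute $\Omega(R)$ to $\vol_t$. These sets $W$ are disjoint.

Finally, each retired cluster has $\mu(A)\le R$ and contains an anchor, and $a_1R_1=O(1)$.
\end{proof}

\paragraph*{Connecting the anchors.}
We build an edge set $\mathcal F$ alongside the algorithm. Let $d_{\mathcal F}$ be $d$ with the edges of $\mathcal F$ contracted, and let $\bar D_t$ be $\bar D$ after step $t$.

\begin{lemma}\label{forest}
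We can compute $\mathcal F$ of length $O(\sum_ta_tR_t)$ such that $d_{\mathcal F}\le2\bar D_t+52R_t$ for all $t$.
\end{lemma}

\begin{proof}
The \emph{width} of a component of $(V,\mathcal F)$ is the largest $R_t$ such that it contains an anchor of step $t$, or zero if there is none.

Suppose the inequality holds before a step of radius $R$. Every point of a cluster $A$ is within $\bar D$-distance $3R$ of an anchor in $A$. So these anchors can be connected at cost $O(R)$ each. Every point of $P_A$ is then within $d_{\mathcal F}$-distance $13R$ of their component, whose width is $R$. Associate $P_A$ with this component.

Suppose that $v,v'$ violate the new inequality. Take a $\bar D_t$-shortest path between them. Replace each passage through a part by a passage through its component, and shortcut so that no component is used twice. If the components used have total width $Y$, the resulting path has $d_{\mathcal F}$-length at most $\bar D_t(v,v')+26Y$.

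The violation implies $Y>2R$ and $\bar D_t(v,v')<26Y$. Add the path to $\mathcal F$. This costs at most $52Y$ and lowers the total width by at least $Y-R\ge Y/2$. Repeat until no violation remains. The total width ever created is at most $\sum_ta_tR_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cvp}]
Let $z_t$ be $z$ after step $t$, and let $T$ be the last step. We show that $\ip{\phi}{b-z_T}=O(\OPT+1)$ for every $\phi$ that is $1$-Lipschitz for $d_{\mathcal F}$.

Put $\phi_t(v)=\min_a(\phi(a)+3\bar D_t(a,v))$, so that $\phi_0=\phi$. By Lemma~\ref{forest}, a minimizer has $\bar D_t(a,v)\le52R_t$, and $0\le\phi-\phi_t\le52R_t$. Hence $\psi_t=\phi_{t-1}-\phi_t$ is $6$-Lipschitz for $\bar D_{t-1}$, is bounded by $52R_t$, and vanishes beyond $D$-distance $55R_t$ from $G'$. Summation by parts gives
\begin{equation}\label{tele}
\ip{\phi}{b-z_T}=\sum_t\ip{\psi_t}{b-z_{t-1}}-\sum_t\ip{\phi-\phi_t}{z_t-z_{t-1}}+\ip{\phi_T}{b-z_T}.
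\end{equation}
The last term is $O(\OPT)$, by Lemma~\ref{sparse} with $W=V$ after shifting $\phi_T$ by a constant.

Fix a step $t$. Let $m_t$ be $\vol_t$ plus the sum of $\mu$ over the clusters of step $t-1$, and let $m_1=|V|R_1$. Call $\psi$ \emph{inner} if it is $O(1)$-Lipschitz for $\bar D_{t-1}$, is bounded by $O(R)$, and vanishes beyond $D$-distance $R$ from $G'$. We claim that
\begin{equation}\label{inner}
\ip{\psi}{b-z_{t-1}}=O(m_t)\quad\text{for inner }\psi .
\end{equation}
This is clear for $t=1$. For $t>1$, put $\beta_P=(1-D(\cdot,P)/r)^+$ for each active part $P$. These functions have disjoint supports, and $r\beta_P$ is a test for the cluster that produced $P$. If $\psi_P$ is the value of $\psi$ on $P$, then $\sum_P\psi_P\beta_P$ contributes $O(m_t)$. The remainder $\psi-\sum_P\psi_P\beta_P$ vanishes on $G$, so it contributes $O(\vol_t)$ by Lemma~\ref{sparse}. This proves \eqref{inner}.

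Now put $\chi_A=(1-D(\cdot,A)/R)^+$ and $\chi=\sum_A\chi_A$. The function $\chi\psi_t$ is inner. The function $(1-\chi)\psi_t$ is a sum of bounded multiples of $A$-tests that vanish on $A$, so it contributes $O(\sum_A\mu(A))$.

Since $R\chi_A$ is an $A$-test, we also have $R|n_A|\le\mu(A)+R|\ip{\chi_A}{b-z_{t-1}}|$. Every signed sum $\sum_A\pm R\chi_A$ is inner. So both terms of step $t$ in \eqref{tele} are $O(m_t+\sum_A\mu(A))$. Lemma~\ref{charge} bounds their sum.

By duality, $b-z_T$ has a flow that costs $O(\OPT+1)$ outside $\mathcal F$. On each edge of $\mathcal F$, subtract the nearest integer from the flow and adjust $z_T$ at the two ends. The resulting $z$ has $\|b-z\|\le O(\OPT+1)+\frac12\sum_{e\in\mathcal F}d(e)=O(\OPT+1)$.
\end{proof}

\section{A Cheap Solution near a Given Set}

\begin{proof}[Proof of Lemma~\ref{local}]
Starting from $Z=F$, we run local search on $\Phi(Z)=c(Z)+Q\|Z-X\|_\rho$, where $Q$ is a large absolute integer. Constants hidden before the last line of the proof do not depend on $Q$. As $\Phi$ is a polynomially bounded multiple of $\eta$, the search ends in polynomial time. We introduce the operations in the order in which they are tried, and derive their consequences at a local optimum.

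Put $N=\|Z-X\|_\rho$ and $N^*=\|S^*-X\|_\rho$. Each is the cost of an optimal pairing in which common elements are paired with themselves, and the others within their class or with $\bot$. Within a class,
\begin{equation}\label{capdiff}
|\tau_i-\tau_{i'}|\le\eta\rho(i,i'),\qquad20\,\tau_i|u_i-u_{i'}|/\theta\le\rho(i,i').
\end{equation}
All balls below are $\rho$-balls in $F$, so each lies in one class.

\paragraph*{Single upgrades.}
The first operation is a single upgrade, with $\Phi$ evaluated exactly. Opening a facility never raises $c$. So in the pairing of $Z$ and $X$, no element of $X$ is paired with $\bot$. The nontrivial pairs are of two kinds.
\begin{itemize}
\item A \emph{link} $(s,x)$ has $s\in Z\setminus X$, $x\in X\setminus Z$, and weight $\rho(s,x)\le\tau_s$.
\item An \emph{extra} is an $s\in Z$ paired with $\bot$.
\end{itemize}
Let $W$ be the total weight of the links and $E$ the set of extras, so that $N=W+\tau(E)$.

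For each $x\in X$, draw an arc from its partner in $Z$ to its partner in $S^*\cup\{\bot\}$. Add an arc $s\to\bot$ for each extra $s$, and an arc $\bot\to o$ for each $o\in S^*$ paired with $\bot$. The arcs split into cycles and \emph{chains}. A chain runs from some $s\in(Z\setminus S^*)\cup\{\bot\}$ through $Z\cap S^*$ to some $o\in(S^*\setminus Z)\cup\{\bot\}$.

Let $\ell$ and $\ell^*$ be the shares of a chain in $N$ and $N^*$. Then $\rho(s,o)\le\ell+\ell^*$, and exchanging $s$ for $o$ changes $N$ by at most $\ell^*-\ell$.

A chain with $u_o>u_s$ defines a \emph{chain upgrade} with some supply $\sigma$. For other chains put $\sigma=0$. In both cases
\begin{equation}\label{chain}
\|u_o\one_o-u_s\one_s-\sigma\|_+\le\ell+\ell^* .
\end{equation}
For a chain upgrade put $g=c(Z)-\|\one_J-\uu_Z-\sigma\|_+\ge0$. Local optimality gives $g+(Q-1)\ell\le(Q+1)\ell^*$. Summing, and using \eqref{super} and \eqref{chain}, we obtain
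\begin{equation}\label{add}
\textstyle c(Z)\le c(S^*)+N+(Q+2)N^*,\qquad\sum_{\text{chain upgrades}}\rho(s,o)\le3N^* .
\end{equation}

\paragraph*{Dense links.}
Let $w(v,r)$ be the weight of the links with an end in $\Ball(v,r)$. Suppose $w(v,200\tau_v)\ge3\tau_v$. On these links, $\tau$ is within one percent of $\tau_v$. Choose some of them with total weight in $[3\tau_v,5\tau_v]$. Open their ends $x$, and close all but one of their ends $s$.

By \eqref{capdiff}, $\sum|u_s-u_x|\le\theta/2$, so the retained facility absorbs the overflow. Thus $c$ rises by $O(\tau_v)$, while $N$ drops by at least $\tau_v$. This is the second operation. At a local optimum, $w(v,200\tau_v)<3\tau_v$ for all $v$.

For each link $(s,x)$, let $r_s$ be the largest $r\le200\tau_s$ with $w(s,r)\ge r/10$. Then $0<r_s\le30\tau_s$. Select \emph{centers} $s$ with disjoint balls $\Ball(s,2r_s)$, greedily by decreasing $r_s$. Every link has an end within $4r_s$ of some center $s$. Hence
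\begin{equation}\label{centers}
\textstyle w(s,2r_s)<r_s/5,\qquad W\le\sum_{\rm centers}r_s\le20W .
\end{equation}

\paragraph*{Closings with credit.}
We use two kinds of closings. Each has a \emph{credit}, which is a guaranteed decrease of $N$.

An \emph{extra closing} $(s',s)$, with $s'\in Z$ and $s\in E$ in one class, removes $s'$. It has demand $u_{s'}\one_{s'}$, fee $0$, and credit $\tau_s-\rho(s',s)$. Credits add up when the $s'$ are distinct and the $s$ are distinct.

A \emph{ball closing} uses a center $s$ and a ball $A=\Ball(s,r)$ with $r\in[r_s,2r_s]$ that separates the ends of no link. Put $Z_A=(Z\setminus E)\cap A$. Call $Y\subseteq A$ \emph{admissible} if it has a perfect matching to $X\cap A$ of $\rho$-cost at most $r_s/40$. Replacing $Z_A$ by $Y$ lowers the total capacity by $m(Y)=u(Z_A)-u(Y\setminus E)$.

Match $Z_A$ to $Y$ through $X\cap A$. By \eqref{capdiff} and \eqref{centers}, the capacity differences along this matching sum to at most $\theta$. Moving the matched capacity along the matching, and everything else through $s$, gives
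\begin{equation}\label{fee}
\|\uu_{Z_A}-\uu_{Y\setminus E}-m(Y)\one_s\|=O\big(r_s(1+|Y\cap E|)\big)=O\big(r_s+\tau(Y\cap E)\big).
\end{equation}
The ball closing uses an admissible $Y$ of least $m(Y)$, found by the matching algorithm of \S\ref{secmoves}. Its demand is $m(Y)\one_s$. Its credit is the resulting decrease in the cost of the pairing, which is at least $r_s/20+\tau(Y\cap E)$. Credits add up over distinct centers. By \eqref{fee}, the fee is $O(1)$ times the credit. So a ball closing with $m(Y)\le0$ improves $\Phi$ by itself, and we apply it.

The last operation is a move whose closings are all of one kind and have additive credits. We apply it if
\[
\textstyle Q\big(\sum\text{credits}-\sum_{\text{upgrades}}\rho(s,o)\big)>\text{cost of the move}.
\]
Suppose that a family of such closings, together with some chain upgrades, satisfies the hypothesis of Lemma~\ref{moves} with the bound $O(c(S^*)+N+N^*)$. Summing the local optimality conditions over the list of moves, and using \eqref{add}, gives
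\begin{equation}\label{credit}
\textstyle\sum\text{credits}\le O\big(c(S^*)+N^*+N/Q\big).
\end{equation}
We exhibit two such families.

\paragraph*{Bounding the extras.}
Each extra $s$ is the last facility of a chain. If this chain starts at $s'\ne\bot$, take the extra closing $(s',s)$. With all chain upgrades, these closings satisfy the hypothesis: each demand cancels the term $-u_{s'}\one_{s'}$ of its own chain, and \eqref{chain} covers the other chains.

The length of the chain up to $s$ bounds $\rho(s',s)$, and it bounds $\tau_s$ if $s'=\bot$. So the credits sum to at least $\tau(E)-W-N^*$. By \eqref{credit}, $\tau(E)\le W+O(c(S^*)+N^*+N/Q)$.

\paragraph*{Bounding the links.}
Call a center $s$ \emph{good} if the pairs of the pairing of $S^*$ and $X$ that meet $\Ball(s,2r_s)$ cost at most $r_s/40$. The other centers have $\sum r_s\le80N^*$.

For a good center, none of these pairs involves $\bot$, because $r_s/40\le\frac34\tau_s$. By \eqref{centers}, some radius in $[r_s,2r_s]$ gives a ball $A$ that separates no two paired facilities in either pairing. Then $S^*\cap A$ is admissible, and every chain lies inside $A$ or outside it.

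Take the ball closings of these balls, and the chain upgrades outside them. They are compatible. The demand of each closing is at most $m(S^*\cap A)$. So \eqref{fee} with $Y=S^*\cap A$ inside the balls, and \eqref{chain} outside them, verify the hypothesis. By \eqref{centers} and \eqref{credit}, $W=O(c(S^*)+N^*+N/Q)$.

Together these bounds give $N=O(c(S^*)+N^*+N/Q)$. For $Q$ large enough, this and \eqref{add} yield $c(Z)+N=O(c(S^*)+N^*)$.
\end{proof}

\end{document}
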